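# Deformations of Abelian Subgroups of Diff<sup>ω</sup>(T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** *A question going back to Rosenberg concerns the connectivity of the space of commuting diffeomorphisms of the circle. We study it for real-analytic diffeomorphisms. We show that any abelian group of orientation preserving analytic circle diffeomorphisms can be deformed to a group of rotations. The deformation keeps all rotation numbers fixed, and the complex annulus on which a given element is univalent never shrinks. In particular the space of analytic actions of* $\mathbf Z^d$ *on the circle is path connected. We also show that it is locally path connected at every linearizable action. No arithmetic condition is required.*

*AMS Subject Classification: 37E10, 37C85, 30C62*

## 1. Introduction.

Let $\mathbf T=\mathbf R/\mathbf Z$, and let $\mathrm{Diff}^\omega(\mathbf T)$ be the group of orientation preserving real-analytic diffeomorphisms of $\mathbf T$, with its usual topology (recalled in Section 2). We write $\rho(g)$ for the rotation number of $g$, and $R_\alpha(x)=x+\alpha$. An *action* of $\mathbf Z^d$ is a $d$-tuple of commuting elements of this group. It is *linearizable* if a single analytic diffeomorphism conjugates all its generators to rotations.

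For $d=1$, any two actions are joined by interpolating their lifts linearly. For $d\ge2$ interpolation destroys commutation, and it is not clear that a given action can be moved outside its conjugacy class at all. With codimension one foliations in mind, Rosenberg asked whether the space of commuting pairs of circle diffeomorphisms is locally connected. This question and the corresponding global one depend on the class of regularity (see [BE], [EN] for their history). Navas [Na] proved path connectedness in class $C^1$, and Eynard-Bontemps and Navas [EN] proved it for diffeomorphisms with absolutely continuous derivative. In class $C^\infty$, Bonatti and Eynard-Bontemps [BE] proved connectedness for actions on the interval, and Benhenda [Be] studied the approximation of commuting circle diffeomorphisms by conjugates of rotations.

These results do not extend to the analytic class. There are no cut-off functions, and the conjugacies which bring an action close to rotations give no control on its complex domain. Linearization theorems ([Mo], [FK]) need arithmetic hypotheses, and Pérez-Marco [PM1] has constructed uncountable abelian groups of analytic circle diffeomorphisms which are not linearizable. To my knowledge the connectivity of the space of analytic actions has remained open.

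Let $B_\eta=\{z\in\mathbf C/\mathbf Z:|\mathrm{Im}\,z|<\eta\}$. Let $\mathcal U_\eta$ be the set of $g\in\mathrm{Diff}^\omega(\mathbf T)$ which extend to univalent maps $B_\eta\to\mathbf C/\mathbf Z$, with the topology of locally uniform convergence on $B_\eta$. Every analytic diffeomorphism lies in some $\mathcal U_\eta$. We prove the following:

**Theorem 1.** *For any abelian subgroup $A$ of $\mathrm{Diff}^\omega(\mathbf T)$ there are homomorphisms $\pi_s:A\to\mathrm{Diff}^\omega(\mathbf T)$, $s\in[0,\infty]$, such that:*

*(i) $\pi_0(g)=g$ and $\pi_\infty(g)=R_{\rho(g)}$ for all $g\in A$.*

*(ii) Each $\pi_s$ preserves rotation numbers, and $\pi_s$ is injective for $s<\infty$.*

*(iii) If $g\in A\cap\mathcal U_\eta$, then $s\mapsto\pi_s(g)$ is a continuous map $[0,\infty]\to\mathcal U_\eta$, and $\pi_s(g)\in\mathcal U_{\eta+s\tanh\pi\eta}$ for $s<\infty$.*

*In particular the space of analytic actions of $\mathbf Z^d$ is path connected for every $d$.*

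The group $A$ need not be finitely generated or countable, and its elements may have periodic points of any type. The same deformation answers the local question near rotations:

**Theorem 2.** *In the space of analytic actions of $\mathbf Z^d$, every linearizable action has a basis of path connected neighbourhoods.*

This includes the trivial action and every action by rotations, whatever its rotation numbers. Local connectedness at non-linearizable actions is not decided here.

The construction can be seen as a converse to that of Pérez-Marco [PM2], who obtains an analytic circle diffeomorphism by uniformizing the complement of a compact set invariant under a germ. Biswas [Bi] showed that a nested family of such compact sets gives a Loewner evolution. Here we start from the circle and produce a Loewner chain by gluing in annuli on which the group acts almost conformally. The gluing map comes from the averaging method of [Na].

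## 2. Conjugacies and Extensions in Diff<sup>ω</sup>(T).

We write $z=x+iy$ for points of the cylinder $\mathcal C=\mathbf C/\mathbf Z$, and put $\mathcal H=\{y>0\}$, $E_\eta=\{y\ge\eta\}$. The map $z\mapsto e^{2\pi iz}$ identifies $\mathcal H$ with the punctured unit disc. The mirror image of a set $X$ under $z\mapsto\bar z$ is denoted by $X^*$.

Let $\mathcal Q$ be the group of quasiconformal homeomorphisms $G$ of $\mathcal C$ such that $G(\bar z)=\overline{G(z)}$ and $G(\mathcal H)=\mathcal H$, and write $\mu_G=\bar\partial G/\partial G$. We use the following classical facts (see [LV]).

**(Q1)** The $K$-quasiconformal elements of $\mathcal Q$ form a compact set for locally uniform convergence. If $G_n\to G$ in this set and $\mu_{G_n}\to0$ essentially uniformly on compact subsets of an open set, then $G$ is conformal on that open set.

**(Q2)** Every quasisymmetric homeomorphism of $\mathbf T$ extends to an element of $\mathcal Q$.

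**(Q3)** The elements of $\mathcal Q$ which are conformal on all of $\mathcal C$ are the real translations.

Call $G\in\mathcal Q$ *admissible* if it is conformal on some $B_\eta$. Its restriction to $\mathbf T$ is then analytic. Conversely, if $g\in\mathcal U_\eta$ and $\eta'<\eta$, then $g$ has an admissible extension which is conformal on $B_{\eta'}$. Indeed $g(\mathbf T+i\eta')$ is an analytic Jordan curve in $\mathcal H$. We uniformize the region above it, use (Q2) to extend $g$ over $E_{\eta'}$, and reflect.

We recall the analytic topology. For $j\ge0$ let $\mathcal E_j$ be the Banach space of bounded holomorphic functions on $B_{2^{-j}}$ which are real on $\mathbf T$, with the sup norm $\|\cdot\|_j$. The analytic functions on $\mathbf T$ form the locally convex inductive limit of the $\mathcal E_j$. A basis of neighbourhoods of $0$ is given by the sets

$$N(\varepsilon)=\Big\{\text{finite sums }\sum_j v_j\ :\ v_j\in\mathcal E_j,\ \|v_j\|_j\le\varepsilon_j\Big\},$$

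where $\varepsilon=(\varepsilon_j)$ runs over positive sequences. The sets $g+N(\varepsilon)$ define the topology of $\mathrm{Diff}^\omega(\mathbf T)$, for which it is a topological group ([KM], §43). A continuous path in $\mathcal U_\eta$ is continuous for this topology.

Near a rotation the topology can be described by dilatations. A *gauge* is a nondecreasing function $\omega:(0,\infty)\to(0,1/2]$, and we put $|\omega|=\sup\omega$. Let $V(\alpha,\omega)$ be the set of $g\in\mathrm{Diff}^\omega(\mathbf T)$ such that $\mathrm{dist}(\rho(g),\alpha)\le|\omega|$ and $g$ has an admissible extension $G$ with

$$|\mu_G(x+iy)|\le\omega(|y|)\quad\text{almost everywhere.}$$

**Proposition 3.** *As $\omega$ runs over all gauges, the sets $V(\alpha,\omega)$ form a basis of neighbourhoods of $R_\alpha$.*

**Proof:** Fix a smooth even function $\chi:\mathbf R\to[0,1]$, equal to $1$ on $[-1/4,1/4]$ and supported in $(-1/2,1/2)$. The letter $C\ge1$ denotes constants depending only on $\chi$.

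We first show that $V(\alpha,\omega)$ is a neighbourhood of $R_\alpha$. If $\|v_j\|_j\le\varepsilon_j$, then by Cauchy's estimates the function $u_j(z)=\chi(2^jy)v_j(z)$, extended by zero, satisfies

$$|\partial u_j|+|\bar\partial u_j|\le C2^j\varepsilon_j .$$

Define $\varepsilon_j$ by $C2^j\varepsilon_j=2^{-j-2}\omega(2^{-j-2})$. For $g=R_\alpha+\sum v_j\in R_\alpha+N(\varepsilon)$ put $G=z+\alpha+\sum u_j$. The finite sum $\sum u_j$ is bounded and $1/4$-Lipschitz, so $G$ is an admissible extension of $g$ with $|\partial G|\ge3/4$. Since $\bar\partial u_j=0$ for $|y|\le2^{-j-2}$, we have $|\bar\partial G|\le\omega(|y|)/2$. Finally $|g-R_\alpha|\le\sum\varepsilon_j\le|\omega|$ on $\mathbf T$, so $g\in V(\alpha,\omega)$.

Conversely let $\varepsilon$ be given. Let $g\in V(\alpha,\omega)$, with extension $G$. By (Q1), (Q3) and the continuity of $\rho$, if $|\omega|$ is small we can write $G=z+\alpha+u$ on $B_4$, where $\delta=\sup_{B_4}|u|\le1$ tends to $0$ with $|\omega|$, uniformly in $G$. The Jacobian of $G$ is at least $\frac34|\partial G|^2$ and $G(B_4)\subset B_5$, so $\|\partial G\|_{L^1(B_4)}\le C$.

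The function $w=\chi(y/8)u$ has compact support and equals $u$ on $B_2$. Since $\cot\pi z$ is a fundamental solution of $\bar\partial$ on $\mathcal C$, we have $u=\sum_{j\ge0}v_j$ on $\mathbf T$, where

$$v_j(z)=\int_{Z_j}\cot\big(\pi(z-\zeta)\big)\,\bar\partial w(\zeta)\,dA(\zeta),\qquad Z_j=\{2^{1-j}<|y|\le2^{2-j}\}.$$

Only finitely many $v_j$ are nonzero, because $G$ is admissible. Each is real on $\mathbf T$ by symmetry. The inequality $|\cot\pi z|\le\coth\pi|y|$ gives

$$\|v_j\|_j\le C2^j\|\bar\partial w\|_{L^1(Z_j)}.$$

For $j\ge1$ we have $\bar\partial w=\mu_G\,\partial G$ on $Z_j$, so $\|v_j\|_j\le C2^j\omega(2^{2-j})$. Also $\|v_0\|_0\le C(|\omega|+\delta)$. We can choose a gauge for which these bounds are at most $\varepsilon_j$ for every $j$. Then $V(\alpha,\omega)\subset R_\alpha+N(\varepsilon)$. $\diamond$

Commutativity will be used only through the next proposition. Its second step is the averaging argument of [Na].

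**Proposition 4.** *Let $g_1,\dots,g_d\in\mathrm{Diff}^\omega(\mathbf T)$ commute, and let $K>1$. There is a quasisymmetric homeomorphism $h$ of $\mathbf T$ such that each $h\circ g_i\circ h^{-1}$ is a $C^1$ diffeomorphism with derivative in $[1/K,K]$.*

**Proof:** For a $C^1$ circle diffeomorphism $f$, let $\Lambda(f)$ be the supremum of $|\int\log Df\,d\nu|$ over its invariant probability measures $\nu$. Passing to limits of empirical measures gives

$$\limsup_{n\to\infty}\frac1n\sup|\log Df^n|\le\Lambda(f).$$

If $\rho(f)$ is irrational then $\Lambda(f)=0$. Indeed $\frac1n\log Df^n$ converges uniformly to a constant by unique ergodicity, and $\int Df^n\,dx=1$. If $\rho(f)$ is rational, the ergodic measures are carried by periodic orbits.

Let $P$ be the set of points which are hyperbolic periodic points of some $g_i$. It is finite by analyticity, and invariant under all the $g_i$ since they commute. For $0<\tau<1$ choose an orientation preserving homeomorphism $h_1$ which is a smooth diffeomorphism off $P$ and satisfies

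$$h_1(p+x)=p+\mathrm{sgn}(x)|x|^\tau$$

near each $p\in P$. It is quasisymmetric. If $g_i(p+x)=p'+x\,a(x)$ with $p,p'\in P$, then $f_i=h_1\circ g_i\circ h_1^{-1}$ satisfies

$$f_i(p+x)=p'+x\,a\big(\mathrm{sgn}(x)|x|^{1/\tau}\big)^\tau .$$

Thus $f_i$ is a $C^1$ diffeomorphism, and its multipliers at periodic orbits are those of $g_i$ raised to the power $\tau$. For $\tau$ small we get $\Lambda(f_i)<\log K$ for all $i$.

Choose $n$ with $\frac1n\sup|\log Df_i^n|\le\log K$ for all $i$. Write $f^k=f_1^{k_1}\circ\dots\circ f_d^{k_d}$, and put

$$u=n^{-d}\sum_{k\in\{0,\dots,n-1\}^d}\log Df^k .$$

Let $h_2$ be a $C^1$ diffeomorphism with derivative proportional to $e^u$. By the chain rule and commutativity,

$$\log D(h_2\circ f_i\circ h_2^{-1})\circ h_2=u\circ f_i+\log Df_i-u=n^{-d}\sum_{k\,:\,k_i=0}(\log Df_i^n)\circ f^k .$$

The last sum has $n^{d-1}$ terms, so the right side has modulus at most $\log K$. We take $h=h_2\circ h_1$. $\diamond$

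## 3. Deformations of Abelian Subgroups of Diff<sup>ω</sup>(T).

A univalent map $\phi:\mathcal H\to\mathcal H$ has *height* $s\ge0$ if $\phi(z)=z+is+o(1)$ as $y\to+\infty$. Then $(\phi(z)-z)/i$ is a holomorphic function of $e^{2\pi iz}$ in the unit disc. It equals $s$ at the origin, and has nonnegative real part by the Schwarz lemma. The Herglotz representation gives

$$|\phi(z)-z|\le s\coth\pi y,\qquad \mathrm{Im}\,\phi(z)\ge y+s\tanh\pi y. \tag{1}$$

For such maps, $\phi_n\to\phi$ means that $\phi_n-\phi\to0$ uniformly on each $E_\eta$.

A *chain* is a family $(\phi_s)_{s\ge0}$ such that $\phi_s$ has height $s$ and

$$|\phi_{s'}(z)-\phi_s(z)|\le|s'-s|\coth\pi y. \tag{2}$$

By (1), $\phi_0$ is the identity. By the theorems of Ascoli, Montel and Hurwitz, the chains form a compact metrizable space $\mathcal L$ for locally uniform convergence in $(s,e^{2\pi iz})$.

For $\phi$ of height $s$ and $\eta>0$ put

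$$\Omega(\phi,\eta)=\mathcal C\setminus\big(\phi(E_\eta)\cup\phi(E_\eta)^*\big).$$

This is an open annulus containing $\mathbf T$ and $\phi(\{0<y<\eta\})$. By (1),

$$\Omega(\phi,\eta)\supset B_{\eta+s\tanh\pi\eta}. \tag{3}$$

Let $G\in\mathcal Q$ be admissible. We say that $F\in\mathcal Q$ is a *transport* of $G$ by $\phi$ if

(a) $F\circ\phi=\phi\circ G$ on $\mathcal H$, and

(b) $F$ is conformal on $\Omega(\phi,\eta)$ for some $\eta>0$.

A transport is admissible. It need not exist, since (b) requires $\phi\circ G\circ\phi^{-1}$ to continue analytically over the whole region between $\phi(\mathcal H)$ and its mirror image.

**Proposition 5.** *(i) A transport of $G$ by $\phi$ is unique if it exists; we denote it by $G^\phi$. If $G$ is conformal on $B_\eta$, then $G^\phi$ is conformal on $\Omega(\phi,\eta)$. The restriction of $G^\phi$ to $\mathbf T$ depends only on that of $G$.*

*(ii) If $G_1^\phi$ and $G_2^\phi$ exist, then $(G_1\circ G_2)^\phi=G_1^\phi\circ G_2^\phi$.*

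*(iii) Almost everywhere, $|\mu_{G^\phi}|\circ\phi=|\mu_G|$ on $\mathcal H$, and $\mu_{G^\phi}=0$ on $\mathcal H\setminus\phi(\mathcal H)$.*

*(iv) Let $G$ be conformal on $B_\eta$ and let $\phi_n\to\phi$. Suppose $F_n\in\mathcal Q$ are uniformly quasiconformal, $F_n\circ\phi_n=\phi_n\circ G$ on $\mathcal H$, and $F_n$ is $K_n$-quasiconformal on $\Omega(\phi_n,\eta)$, with $K_n\to1$. Then $G^\phi$ exists and $F_n\to G^\phi$.*

**Proof:** (i) Condition (a) determines $F$ on $\phi(\mathcal H)$, and symmetry determines it on $\phi(\mathcal H)^*$. By (b) and analytic continuation it is then determined on the connected set $\Omega(\phi,\eta)$, hence everywhere.

If $G$ is conformal on $B_\eta$, then (a) shows that $F$ is conformal on $\phi(\{0<y<\eta\})$ and on its mirror image. Together with (b) this gives conformality on $\Omega(\phi,\eta)$. Two admissible extensions of one diffeomorphism agree on some $B_\eta$. Their transports therefore agree on $\phi(\{0<y<\eta\})$, hence on $\Omega(\phi,\eta)\supset\mathbf T$.

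(ii) Condition (a) is clear. Suppose both $G_1$ and $G_2$ are conformal on $B_\eta$. Then $G_1^\phi\circ G_2^\phi$ is conformal outside $\phi(E_\eta\cup G_2^{-1}(E_\eta))$ and its mirror image. The set $E_\eta\cup G_2^{-1}(E_\eta)$ lies in some $E_{\eta'}$ with $\eta'>0$, which gives (b).

(iii) follows directly from (a) and (b).

(iv) By (Q1), every subsequence of $(F_n)$ has a limit point $F\in\mathcal Q$, and $F$ satisfies (a). Since $\phi_n\to\phi$ uniformly on $E_\eta$, every compact subset of $\Omega(\phi,\eta)$ lies in $\Omega(\phi_n,\eta)$ for large $n$. So $F$ satisfies (b), by (Q1). By uniqueness the whole sequence converges. $\diamond$

The main step is to construct chains which almost transport finitely many commuting maps.

**Proposition 6.** *Let $S\subset\mathrm{Diff}^\omega(\mathbf T)$ be a finite set of commuting maps, and let $K>1$. There is a chain $(\phi_s)$ with the following property. For every $g\in S$, every extension $G\in\mathcal Q$ of $g$ which is conformal on some $B_\eta$, and every $s\ge0$, there is $F\in\mathcal Q$ such that*

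$$F\circ\phi_s=\phi_s\circ G\ \text{ on }\mathcal H,\qquad \rho(F|_{\mathbf T})=\rho(g),$$

*and $F$ is $K$-quasiconformal on $\Omega(\phi_s,\eta)$.*

**Proof:** The idea is to weld a straight annulus to the boundary of $\mathcal H$, using the homeomorphism $h$ of Proposition 4. On the new annulus we let $g$ act by $h\circ g\circ h^{-1}$ on each horizontal circle, which is an almost conformal map. Uniformizing the enlarged surface gives $\phi_s$. The distortion of $h$ may be very large, but it does not enter the estimate.

Let $h$ be given by Proposition 4 for $S$ and $K$, and let $H\in\mathcal Q$ extend $h$. By the measurable Riemann mapping theorem there is a quasiconformal homeomorphism $W$ of $\mathcal C$, fixing both ends, such that $W$ is conformal on $\{y<0\}$ and $W\circ H$ is conformal on $\mathcal H$. For $t\ge0$ put

$$Y_t=\{y>-t\},\qquad D_t=W(Y_t).$$

In the coordinate $e^{2\pi iz}$, and after adding the origin, the $D_t$ are Jordan domains which increase with $t$ and exhaust the plane. Let $\psi_t:D_t\to\mathcal H$ be the conformal map fixing the upper end, normalized by a real translation so that

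$$\phi^t=\psi_t\circ W\circ H:\mathcal H\to\mathcal H$$

has a height $s(t)$. Then $2\pi s(t)$ is the logarithm of the ratio of the conformal radii of $D_t$ and $D_0$. It is strictly increasing by the Schwarz lemma, continuous by Carathéodory's kernel theorem, and tends to infinity. So $t\mapsto s(t)$ is a homeomorphism of $[0,\infty)$, and we define $\phi_{s(t)}=\phi^t$.

For $t<t'$, the map $\psi_{t'}\circ\psi_t^{-1}$ has height $s(t')-s(t)$. Apply the first inequality of (1) to it at the point $\phi^t(z)$, whose imaginary part is at least $y$. This gives (2), so $(\phi_s)$ is a chain.

Now let $g$ and $G$ be as in the statement, and put $\sigma=h\circ g\circ h^{-1}$. Define a homeomorphism $\hat G$ of $\mathcal C$ by

$$\hat G=H\circ G\circ H^{-1}\ \text{ on }\{y\ge0\},\qquad \hat G(x+iy)=\sigma(x)+iy\ \text{ on }\{y\le0\}.$$

The two definitions agree on $\mathbf T$. The map $\hat G$ is quasiconformal, preserves every $Y_t$, and is $K$-quasiconformal on $\{y<0\}$ because $1/K\le D\sigma\le K$.

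The map $\Theta=\psi_t\circ W:Y_t\to\mathcal H$ is quasiconformal and extends to a homeomorphism of the closures. Let $F\in\mathcal Q$ be the extension by reflection of $\Theta\circ\hat G\circ\Theta^{-1}$. Since $\phi^t=\Theta\circ H$ on $\mathcal H$, we have $F\circ\phi^t=\phi^t\circ G$. On $\mathbf T$, the map $F$ is conjugate to $\sigma$, and hence to $g$, by an orientation preserving homeomorphism. So it has rotation number $\rho(g)$.

Up to $\Theta(\mathbf T)$, which has zero area, the set $\Omega(\phi^t,\eta)\cap\mathcal H$ is the union of

$$\phi^t(\{0<y<\eta\})\qquad\text{and}\qquad\Theta(\{-t<y<0\}).$$

On the first set $F$ is conformal. On the second it is $K$-quasiconformal, because $\Theta$ is conformal on $\{-t<y<0\}$ and $\hat G$ preserves this annulus. By symmetry $F$ is $K$-quasiconformal on $\Omega(\phi^t,\eta)$. $\diamond$

Note that on the rest of $\mathcal C$ the dilatation of $F$ is bounded by that of $G$. So $F$ is quasiconformal with a constant depending only on $K$ and $G$.

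**Proof of Theorem 1:** For each finite set $S\subset A$ and each $n\ge1$, choose a chain $\phi^{S,n}$ given by Proposition 6 with $K=1+1/n$. The closures in $\mathcal L$ of the sets

$$\{\phi^{S',n'}:S'\supset S,\ n'\ge n\}$$

have the finite intersection property. Let $(\phi_s)$ be a chain lying in all of them.

Fix $g\in A$. There is a sequence of chains $\phi^{S_n,m_n}$ converging to $(\phi_s)$, with $g\in S_n$ and $m_n\to\infty$. For any admissible extension $G$ of $g$ and any $s$, the maps $F_n$ supplied by Proposition 6 satisfy the hypotheses of Proposition 5 (iv). Hence $G^{\phi_s}$ exists and is their limit. We define

$$\pi_s(g)=G^{\phi_s}|_{\mathbf T}\in\mathrm{Diff}^\omega(\mathbf T).$$

By Proposition 5 (i) and (ii), this does not depend on $G$, and $\pi_s$ is a homomorphism. As $\phi_0$ is the identity, $\pi_0(g)=g$. By continuity of the rotation number, $\rho(\pi_s(g))=\rho(g)$.

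If $\pi_s(g)$ is the identity, then $G^{\phi_s}$ is the identity on some $\Omega(\phi_s,\eta)$. By (a), $G$ is then the identity on $\{0<y<\eta\}$, so $g$ is the identity. Thus $\pi_s$ is injective.

We put $\pi_\infty(g)=R_{\rho(g)}$. This is a homomorphism, since $\rho$ is one on any abelian group of circle homeomorphisms. It remains to prove (iii).

Let $g\in A\cap\mathcal U_\eta$. For $\eta'<\eta$ choose an extension $G$ which is conformal on $B_{\eta'}$. By Proposition 5 (i) and (3), $G^{\phi_s}$ is conformal on $B_{\eta'+s\tanh\pi\eta'}$. Letting $\eta'\to\eta$ gives $\pi_s(g)\in\mathcal U_{\eta+s\tanh\pi\eta}$.

By Proposition 5 (iii), the maps $G^{\phi_s}$ are quasiconformal uniformly in $s$. If $s_n\to s<\infty$, then $\phi_{s_n}\to\phi_s$ by (2), so $G^{\phi_{s_n}}\to G^{\phi_s}$ by Proposition 5 (iv). If $s_n\to\infty$, then by (3) and (Q1) any limit point of $G^{\phi_{s_n}}$ is conformal on all of $\mathcal C$. It is a translation by (Q3), and its rotation number is $\rho(g)$. Hence $s\mapsto\pi_s(g)$ is continuous on $[0,\infty]$ for locally uniform convergence on $B_{\eta'}$, for every $\eta'<\eta$. This proves (iii).

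Finally, any action $(g_1,\dots,g_d)$ of $\mathbf Z^d$ is joined by the path $(\pi_s(g_1),\dots,\pi_s(g_d))$ to an action by rotations. The actions by rotations form a torus, which is path connected. $\diamond$

The local statement holds because a chain can only move dilatation away from the circle.

**Proof of Theorem 2:** Conjugation by an analytic diffeomorphism is a homeomorphism of the space of actions. So it suffices to treat an action $(R_{\alpha_1},\dots,R_{\alpha_d})$. For a gauge $\omega$, let $\mathcal V_\omega$ be the set of actions $(g_1,\dots,g_d)$ with $g_i\in V(\alpha_i,\omega)$ for all $i$. By Proposition 3 these sets form a basis of neighbourhoods. We show that each is path connected.

Let $(g_1,\dots,g_d)\in\mathcal V_\omega$, and let $G_i$ be an admissible extension of $g_i$ with $|\mu_{G_i}|\le\omega(|y|)$. Apply the proof of Theorem 1 to the group generated by the $g_i$. Then $G_i^{\phi_s}$ is an admissible extension of $\pi_s(g_i)$. By Proposition 5 (iii), its dilatation vanishes almost everywhere on $\mathcal H\setminus\phi_s(\mathcal H)$. By the same statement, (1) and the monotonicity of $\omega$, for almost every $z\in\mathcal H$ we have

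$$\big|\mu_{G_i^{\phi_s}}(\phi_s(z))\big|=|\mu_{G_i}(z)|\le\omega(\mathrm{Im}\,z)\le\omega(\mathrm{Im}\,\phi_s(z)).$$

Rotation numbers are unchanged, so $\pi_s(g_i)\in V(\alpha_i,\omega)$ for all $s\in[0,\infty]$. Thus the action is joined inside $\mathcal V_\omega$ to $(R_{\rho(g_1)},\dots,R_{\rho(g_d)})$. Moving each $\rho(g_i)$ to $\alpha_i$ along a shortest arc joins this action to $(R_{\alpha_1},\dots,R_{\alpha_d})$, again inside $\mathcal V_\omega$. $\diamond$

We conclude by describing the path components for an arbitrary finitely generated abelian group, possibly with torsion:

**Theorem 7.** *Let $\Gamma$ be a finitely generated abelian group, and consider the space of its orientation preserving analytic actions on $\mathbf T$.*

*(i) For every homomorphism $\alpha:\Gamma\to\mathbf T$, the actions with rotation numbers $\alpha$ form a nonempty path connected set.*

*(ii) Two actions lie in the same path component if and only if their rotation numbers agree on the torsion subgroup of $\Gamma$.*

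**Proof:** By Theorem 1, applied to its image, every action with rotation numbers $\alpha$ is joined through such actions to $\gamma\mapsto R_{\alpha(\gamma)}$. This gives (i). The rotation number is continuous, and the path components of $\mathrm{Hom}(\Gamma,\mathbf T)$ are indexed by the restrictions to the torsion subgroup. Together with (i) this gives (ii). $\diamond$
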